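# Measure equivalence rigidity of Atiyah–Kodaira groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the fundamental groups of the Atiyah–Kodaira surfaces are superrigid for measure equivalence. More generally, let $C$ be a compact Riemann surface of genus at least $2$, and let $X$ be a finite cover of $C\times C$ branched along the diagonal. Then any countable group measure equivalent to $\pi_1(X)$ is virtually isomorphic to it. The proof shows that every coupling respects the two fibrations of $X$, and then that it induces isomorphisms between the Bass–Serre trees of the multitwists in the monodromy.

## 1. Introduction

This paper concerns the classification of surface bundles over surfaces under the following relation.

**Definition 1.1** (Gromov [Gro93]). A *coupling* of two countable groups $G,G'$ is a nonzero standard measure space $\Sigma$ with a measure-preserving action of $G\times G'$, such that each factor acts freely with a fundamental domain of finite measure. The groups are *measure equivalent* if they have a coupling.

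Groups that agree up to finite-index subgroups and finite kernels are called *virtually isomorphic*, and are always measure equivalent. A group is *ME-superrigid* if every countable group measure equivalent to it is virtually isomorphic to it.

Hyperbolic surface groups are far from rigid, since they are measure equivalent to $F_2$. Their products are no better: the class of $F_2\times F_2$ contains all lattices in $\mathrm{PSL}_2(\mathbb R)^2$. It is natural to ask what becomes of this flexibility when the product is twisted into a nontrivial bundle. The $\ell^2$-Betti numbers, which are projective invariants of measure equivalence [Gab02], give no information, because they are concentrated in degree $2$ for all such bundles. We answer the question for the classical bundles of nonzero signature.

Let $C$ be a compact Riemann surface of genus $\mathsf g\ge2$. A *diagonal cover* is a connected smooth projective surface $X$ with a finite morphism $X\to C\times C$ whose branch locus is exactly the diagonal. The cover need not be Galois. The surfaces of Kodaira [Kod67] and Atiyah [Ati69] are diagonal covers, and so are those studied in [CP21].

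**Theorem 1.2.** *The fundamental group of every diagonal cover is ME-superrigid.*

As far as we know, these are the first aspherical projective varieties with this property. We do not treat arbitrary surface bundles, as the proof uses commuting free subgroups and a multitwist in the monodromy.

### 1.1. Some history

Furman proved that a group measure equivalent to a lattice in a higher rank simple Lie group is virtually a lattice in that Lie group [Fur99]. Monod and Shalom obtained rigidity theorems for products [MS06]. The first infinite ME-superrigid groups were the mapping class groups, by work of Kida [Kid08, Kid10]. Later examples include certain amalgams [Kid11], $\mathrm{Out}(F_N)$ [GH21] and handlebody groups [HH21].

The closest result to ours is due to Chifan and Kida [CK15], who proved superrigidity for most surface braid groups. These include the fundamental group of the complement of the diagonal in $C\times C$. Our groups are quotients of its finite-index subgroups, obtained by filling the diagonal back in. The argument of [CK15] rests on the computation of the automorphism group of a complex of curves. We use no such computation.

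On the topological side, Chen [Che18] and Salter–Tshishiku [ST20] showed that certain Atiyah–Kodaira manifolds fiber in exactly two ways. Proposition 4.1 below is a measurable form of this statement. It also yields the statement itself for all diagonal covers and all their finite covers.

### 1.2. Some consequences

**Corollary 1.3.** *Let $G$ be the fundamental group of a diagonal cover. If a free ergodic probability measure-preserving action of $G$ is stably orbit equivalent to such an action of any countable group, then the two actions are virtually conjugate.*

**Corollary 1.4.** *Let $X$ be a diagonal cover and $M$ a closed oriented aspherical $4$-manifold. Then $\pi_1(M)$ and $\pi_1(X)$ are measure equivalent if and only if $M$ and $X$ have homotopy equivalent finite covers. In that case $|\mathrm{sign}(M)|/\chi(M)=\mathrm{sign}(X)/\chi(X)$. The Atiyah–Kodaira groups fall into infinitely many measure equivalence classes.*

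### 1.3. On the proof

Let $\mathrm{Comm}(G,G')$ be the set of isomorphisms from finite-index subgroups of $G$ to finite-index subgroups of $G'$, two being identified when they agree on a finite-index subgroup. The group $G\times G'$ acts on it by $(h,h')\cdot\phi=\mathrm{ad}_{h'}\circ\phi\circ\mathrm{ad}_h^{-1}$. By a general method of Furman, Theorem 1.2 follows from the next statement.

**Theorem 1.5.** *Let $G,G'$ be fundamental groups of diagonal covers. Every coupling of $G$ and $G'$ has an almost everywhere equivariant Borel map to $\mathrm{Comm}(G,G')$.*

We work with measured groupoids, following Kida, in the formulation of [GH21]. The main tool is Adams' argument [Ada94]. It attaches to an amenable subgroupoid a canonical pair of boundary points, which its normalizer must preserve.

The first step is to recognize the fibers. Moving one point of $C$ inside a subsurface commutes with moving a second point in the complement. Adams' argument propagates information along these commutations, and shows that a coupling matches the fiber subgroups of $G$ with those of $G'$.

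The second step applies to many extensions of surface groups. A multitwist in the monodromy determines an action of the fiber group on a tree, and we show that a fiber-preserving coupling induces an isomorphism from this tree to another one. The isomorphisms attached to two filling multicurves are determined by finitely many choices. So the coupling maps to a countable set, and this forces commensurability. Rigid patterns in the fiber play a similar role in the quasi-isometric rigidity theorems of [FM02, DDLS24].

### 1.4. Structure of the paper

Sections 2 and 3 contain preliminaries on surfaces and on groupoids. The two steps are carried out in Sections 4 and 5, and Section 6 concludes.

## 2. Preliminaries on surfaces

### 2.1. Surface extensions

Let $S$ be a closed oriented surface of genus at least $2$, and let $N=\pi_1(S,*)$, identified with $\mathrm{Inn}(N)$. A *surface extension* is a group $G$ with
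$$N\le G\le\mathrm{Aut}^+(N)=\mathrm{Mod}(S,*).$$
We write $Q=G/N\le\mathrm{Mod}(S)$, and $Z(V)$ for the centralizer in $G$ of a subgroup $V$. Since roots in $N$ are unique, every finite-index subgroup of $G$ has trivial centralizer. In other words, $G$ is ICC.

Curves are simple, essential and taken up to isotopy. A multicurve $\sigma$ has a dual $N$-tree $T_\sigma$, whose edges are the lifts of the curves of $\sigma$. We write $N_v$ and $N_e$ for vertex and edge stabilizers. Edge stabilizers are maximal cyclic, and a nontrivial element of $N$ fixes at most one edge. A *subsurface subgroup* is a vertex stabilizer of some $T_\sigma$, where $\sigma$ may be empty. Subsurface subgroups are nonabelian and closed under taking roots in $N$.

Let $t\in Q$ be a multitwist with support exactly $\sigma\neq\emptyset$. For each vertex $v$ of $T_\sigma$, there is a unique lift $t_v\in G$ of $t$ that centralizes $N_v$. The centralizer in $N$ of any nontrivial power of $t_v$ is exactly $N_v$. If $e=vw$ is an edge, then $t_v$ and $t_w$ commute and $t_vt_w^{-1}\in N_e$.

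We call $G$ *pure* if $Q$ acts trivially on $H_1(S;\mathbb Z/3)$. In that case Ivanov's results [Iva92] apply both to $Q\le\mathrm{Mod}(S)$ and to $G\le\mathrm{Mod}(S,*)$. These groups are torsion-free. An element that preserves a finite set of curves fixes each of them. If the restriction of an element to an invariant subsurface has finite order, then that restriction is trivial.

### 2.2. The fundamental group of a diagonal cover

Let $X$ be a diagonal cover and $G=\pi_1(X)$. Near the ramification locus, the covering map has the form $(z,w)\mapsto(z,z+w^k)$. So both projections $X\to C$ are submersions. Their Stein factorizations are surface bundles $X\to B_i$, with $B_i\to C$ unramified. Let $p_i\colon G\to\pi_1(C)$ be the induced maps, and set $N_i=\ker p_i$ and $Q_i=p_i(G)$. Then $N_i$ is the fundamental group of the fiber $S_i$.

**Lemma 2.1.** *For $i=1,2$, the pair $(G,N_i)$ is a surface extension, and $Q_i$ contains a nontrivial multitwist and a pseudo-Anosov class.*

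*Proof.* Take $i=1$. The second projection restricts to a ramified cover $S_1\to C$. Hence $p_2(N_1)$ has finite index in $\pi_1(C)$. Also $N_1\cap N_2\ne1$, since otherwise $S_1\to C$ would lift to a degree one map onto an unramified cover of $C$.

The centralizer of $N_1$ in $G$ has trivial image under $p_2$, so it lies in the surface group $N_2$. There it centralizes the nontrivial normal subgroup $N_1\cap N_2$, so it is trivial. Thus $G$ embeds in $\mathrm{Aut}^+(N_1)$.

Pushing a point of $C$ around a simple loop is a product of two disjoint Dehn twists. The monodromy along a suitable power of this loop is therefore a multitwist of $S_1$, and it is nontrivial because the monodromy is injective. Finally, a non-isotrivial holomorphic family over a compact curve has irreducible monodromy [Shi97], and an infinite irreducible subgroup of $\mathrm{Mod}(S_1)$ contains a pseudo-Anosov class [Iva92]. ∎

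### 2.3. Pushing along nonseparating loops

Let $P$ be the fundamental group of the complement of the diagonal in $C\times C$, based at $(x_1,x_2)$. The complement of the ramification locus in $X$ gives a finite-index subgroup $P_0\le P$ and a surjection $\psi\colon P_0\to G$. This surjection commutes with the projections $p_i$, so $\psi(P_0\cap\ker p_i)=N_i$. Fix $m\geq1$ such that $a^m\in P_0$ for all $a\in P$, and write $\bar a=\psi(a^m)$.

Let $\mathcal L_1\subset P$ be the set of elements that fix $x_2$ and move $x_1$ along a nonseparating simple loop in $C\setminus\{x_2\}$. Define $\mathcal L_2$ symmetrically. Both sets are invariant under conjugation. If $a\in\mathcal L_i$, then $p_i(\bar a)\neq1$, so $\bar a$ has infinite order.

Call $a,a'\in\mathcal L_1$ *neighbors* if both are carried by a subsurface $A$ containing $x_1$ but not $x_2$, where $A$ is a one-holed torus or a pair of pants with connected complement. The complement of $A$ then has negative Euler characteristic and carries an element of $\mathcal L_2$. Motions of $x_2$ in this complement commute with $a$ and $a'$. Hence $\bar a$ and $\bar a'$ are both centralized by a nonabelian free subgroup of $G$, and by $\bar b$ for some $b\in\mathcal L_2$.

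**Lemma 2.2.** *Any two elements of $\mathcal L_1$ are joined by a chain of neighbors. The same holds for $\mathcal L_2$.*

*Proof.* We use the method of [Put08]. The group of mapping classes of $C$ fixing $x_1$ and $x_2$ acts transitively on $\mathcal L_1$ and preserves the relation. So it suffices to fix $a_0\in\mathcal L_1$ and to check that $a_0$ and $s\cdot a_0$ are neighbors for all $s$ in a generating set.

By the Birman exact sequence, we may take two kinds of generators [FM12]:

- pushes of $x_1$ along the edges of a standard $4\mathsf g$-gon that is centered at $x_2$ and has $a_0$ as an edge;
- lifts of the Humphries twists generating $\mathrm{Mod}(C,x_2)$, whose curves we choose to meet $a_0$ at most once.

Let $\delta$ be the loop or curve defining $s$. Either $s$ fixes $a_0$, or a regular neighborhood of $a_0\cup\delta$ is a subsurface $A$ as above that carries both $a_0$ and $s\cdot a_0$. ∎

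## 3. Preliminaries on couplings and groupoids

### 3.1. The groupoid of a coupling

We refer to [GH21, Sections 3 and 4] for background. Let $\Sigma$ be a coupling of $G$ and $G'$. Choose fundamental domains for the two factors whose intersection $Y$ meets almost every $(G\times G')$-orbit. Let $\mathcal G$ be the restriction to $Y$ of the action groupoid of $G\times G'$. The two labels of an arrow define cocycles $\rho\colon\mathcal G\to G$ and $\rho'\colon\mathcal G\to G'$ with trivial kernel.

The cocycle $\rho$ identifies $\mathcal G$ with a restriction of the groupoid of the finite measure-preserving action $G\curvearrowright\Sigma/G'$, and symmetrically for $\rho'$. We write $\mathcal G_A=\rho^{-1}(A)$ and $\mathcal G'_{A'}=\rho'^{-1}(A')$.

Null sets are discarded without comment, and $U,W$ always denote Borel subsets of $Y$ of positive measure. A cocycle is *nowhere trivial* on a subgroupoid if it is nontrivial on every restriction. A subgroupoid is *everywhere nonamenable* if every restriction is nonamenable. We say that $\mathcal H$ *normalizes* $\mathcal A$ if $\mathcal H$ is a countable union of bisections, each conjugating the restriction of $\mathcal A$ to its source onto the restriction to its range. For instance, $\mathcal G_B$ normalizes $\mathcal G_A$ when $B$ normalizes $A$.

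The following facts hold equally with $G$ and $G'$ exchanged.

**(G1)** Let $h\in G$ have infinite order. Almost every $y\in U$ is the range of arrows of $\mathcal G|_U$ labeled $h^n$, for a set of integers $n$ that is unbounded above and below. This is Poincaré recurrence.

**(G2)** If $h_1,h_2\in G$ generate a nonabelian free group, then $\mathcal G_{\langle h_1\rangle}|_U$ and $\mathcal G_{\langle h_2\rangle}|_U$ generate a nonamenable groupoid, for every $U$ [Kid10, Lemma 3.20].

**(G3)** Let $c\colon\mathcal H\to L$ be a cocycle with trivial kernel into a countable group. If there is an $\mathcal H$-equivariant map to a space on which $L$ acts Borel amenably, then $\mathcal H$ is amenable ([Kid08, Proposition 4.33]; see [GH21, Section 3] for this form). In particular, $\mathcal H$ is amenable whenever $L$ is.

### 3.2. Comparing subgroups at a point

Let $A\le G$ and $A'\le G'$. We write $A\prec_yA'$ if $y$ belongs to the essential union of all sets $U$ such that $\rho'(\mathcal G_A|_U)\subset A'$. We define $A'\prec_yA$ symmetrically, and write $A\simeq_yA'$ when both relations hold. Only countably many subgroups will occur, so the following hold for almost every $y$.

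**(P1)** If $A\prec_yA'$ and $B\prec_yB'$, then $A\cap B\prec_yA'\cap B'$. If $A\prec_yA'$ and $A$ contains an element of infinite order, then $A'\neq1$.

**(P2)** If $A\prec_yA'\prec_yB$, then every element of $A$ has a positive power in $B$.

**(P3)** If an arrow from $x$ to $y$ has labels $(h,h')$, then $A\prec_xA'$ if and only if $hAh^{-1}\prec_yh'A'h'^{-1}$.

Properties (P1) and (P2) follow from the definition and (G1). For (P3), conjugate by the bisection consisting of all arrows with labels $(h,h')$.

Now let $D$ be a countable $G'$-set. We say that $d\in D$ is *$A$-periodic at $y$* if $y$ belongs to the essential union of all $U$ such that $\rho'(\mathcal G_A|_U)$ preserves a finite subset of $D$ containing $d$.

**Lemma 3.1.** *Let $A,B\le G$, with $B$ normalizing $A$. For almost every $y$, an element of $D$ is $AB$-periodic at $y$ if and only if it is both $A$-periodic and $B$-periodic at $y$.*

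*Proof.* The space $\Omega=(\Sigma\times D)/G'$ fibers over $\Sigma/G'$ with fiber $D$, and carries a measure-preserving action of $G$. Let $\Omega_A$ be the essential union of its $A$-invariant subsets of finite measure.

We claim that $d$ is $A$-periodic at $y$ exactly when $(y,d)\in\Omega_A$. Indeed, an invariant set of finite measure has finite fibers, which take countably many values and so are constant on the pieces of a countable partition. Conversely, if $\rho'(\mathcal G_A|_U)$ preserves a finite set $F$, then the $A$-saturation of $U\times F$ has fibers of cardinality at most $|F|$.

It remains to prove that $\Omega_A\cap\Omega_B\subset\Omega_{AB}$. Let $E$ be a $B$-invariant set of finite measure, and let $f\ge0$ be the orthogonal projection of $1_E$ onto $L^2(\Omega)^A$. Since $B$ normalizes $A$, the function $f$ is $AB$-invariant. If $E'$ is $A$-invariant of finite measure, then pairing $1_E$ with the indicator of $E'\cap\{f=0\}$ shows that $f>0$ almost everywhere on $E\cap E'$. So the sets $\{f>1/n\}$, which are $AB$-invariant and of finite measure, cover $E\cap\Omega_A$. ∎

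Suppose that $N'\unlhd G'$ has torsion-free quotient $Q'$, and take $D=Q'$. Then $1$ is $A$-periodic at $y$ if and only if $A\prec_yN'$. In this case $\Omega=\Sigma/N'$.

**Definition 3.2.** Let $N\unlhd G$ and $N'\unlhd G'$. The coupling is *$(N,N')$-fibered* if $\Sigma/N'$ is a countable union of $N$-invariant sets of finite measure, and $\Sigma/N$ is a countable union of $N'$-invariant sets of finite measure.

This condition depends only on the action of $N\times N'$. The set $\Omega_N\subset\Sigma/N'$ is invariant under $G\times Q'$. So when both quotients are torsion-free, the coupling is fibered if and only if $N\simeq_yN'$ for almost every $y$.

### 3.3. Adams' argument

For a closed hyperbolic surface group $L$, let $\partial^{(2)}L$ be the compact space of nonempty subsets of $\partial L$ with at most two points. The action of $L$ on it is topologically amenable.

**Lemma 3.3** (Adams [Ada94, Lemmas 3.2 and 3.3, Proposition 5.1]; see also [GH21, Section 12]). *Let $c$ be a cocycle into a countable group that contains $L$ as a normal subgroup. Let $\mathcal A$ be a subgroupoid on which $c$ is $L$-valued and nowhere trivial. Assume that $\mathcal A$ is amenable, or more generally that it has an equivariant map to $\mathrm{Prob}(\partial L)$. Then $\mathcal A$ has a largest equivariant map to $\partial^{(2)}L$. This map is equivariant under every subgroupoid that normalizes $\mathcal A$.*

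Here "largest" means that the map contains every map that is equivariant under some restriction of $\mathcal A$. The last assertion follows from this uniqueness property.

**Lemma 3.4.** *Let $1\to N'\to G'\to Q'\to1$ be exact, with $N'$ and $Q'$ closed hyperbolic surface groups. Then $G'$ acts amenably on $\partial^{(2)}Q'\times\partial^{(2)}N'$.*

*Proof.* This is the usual argument for extensions [BO08, Proposition 5.1.11]. Let $s\colon Q'\to G'$ be a section. Take continuous, almost equivariant maps $\mu\colon\partial^{(2)}Q'\to\mathrm{Prob}(Q')$ and $\nu\colon\partial^{(2)}N'\to\mathrm{Prob}(N')$, with the values of $\mu$ supported in a fixed finite set. Consider
$$(\eta,\xi)\longmapsto\sum_{q\in Q'}\mu(\eta)(q)\;s(q)\cdot\nu\big(s(q)^{-1}\xi\big).$$
Choosing first $\mu$ and then $\nu$, we can make this map as close to equivariant as we wish on any finite subset of $G'$. ∎

We also need Kida's version of Adams' argument for mapping class groups.

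**Lemma 3.5** (Kida). *Let $R$ be an oriented finite-type hyperbolic surface containing an essential curve, and let $c$ be a cocycle into a torsion-free subgroup of $\mathrm{Mod}(R)$. Let $\mathcal A$ be amenable, with $c$ nowhere trivial on $\mathcal A$. Let $\mathcal H$ normalize $\mathcal A$ and be everywhere nonamenable, with $c|_{\mathcal H}$ of trivial kernel. Then for some $W$, the sets $c(\mathcal A|_W)$ and $c(\mathcal H|_W)$ preserve a common nonempty multicurve.*

*Proof.* This is contained in [Kid08, Chapter 4]; see also [HH21, Section 3]. We recall how it follows from the results there. Let $\mathcal C(y)$ be the set of curves that are periodic under $\mathcal A$ at $y$. It is equivariant under both $\mathcal A$ and $\mathcal H$.

The set $\mathcal C(y)$ does not fill $R$. Otherwise a restriction of $\mathcal A$ would preserve a finite filling set, and $c$ would be trivial on that restriction. If $\mathcal C(y)$ is nonempty on a set of positive measure, then the boundary of the subsurface it fills is the required multicurve.

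Otherwise $\mathcal A$ is irreducible and amenable. Kida proves that it then has a largest equivariant map to the set of pairs of points in the boundary of the curve graph, and that the action of $\mathrm{Mod}(R)$ on this set is amenable. The map is $\mathcal H$-equivariant, which contradicts (G3). ∎

### 3.4. From countable sets to commensurations

**Lemma 3.6.** *Let $\Sigma$ be a coupling of $G$ and $\Lambda$ with an equivariant map to a countable $(G\times\Lambda)$-set $\mathcal K$ on which $G$ acts freely. Then $G$ and $\Lambda$ are virtually isomorphic. If $\Lambda$ also acts freely on $\mathcal K$, then $\Sigma$ has an equivariant map to $\mathrm{Comm}(G,\Lambda)$.*

*Proof.* Let $\kappa\in\mathcal K$ have a preimage of measure $v>0$. The $G$-translates of this preimage are disjoint, so $v<\infty$. The group $\mathrm{Stab}_\Lambda(\kappa)$ preserves a set of finite positive measure, so it is finite.

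Within the orbit $(G\times\Lambda)\kappa$, each $G$-orbit contributes $v$ to the covolume of $G$, and each $\Lambda$-orbit contributes $v/|\mathrm{Stab}_\Lambda(\kappa)|$ to the covolume of $\Lambda$. So there are finitely many of each. Therefore $\mathrm{Stab}_{G\times\Lambda}(\kappa)$ projects to both factors with finite kernel and finite-index image.

If both actions are free, this stabilizer is the graph of a commensuration, which depends equivariantly on $\kappa$. ∎

## 4. Recognizing the two fibrations

In this section, $G$ is the fundamental group of a diagonal cover, and $G'$ is an extension as in Lemma 3.4. We fix a coupling, and let $c\colon\mathcal G\to Q'$ be the composition of $\rho'$ with the quotient map.

**Proposition 4.1.** *For almost every $y\in Y$, either $N_1\prec_yN'$ or $N_2\prec_yN'$.*

We start with an observation:

$(\ast)$ No restriction of $\mathcal G$ has a $c$-equivariant map to $\partial^{(2)}Q'$.

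Indeed, $G'$ contains a nonabelian free group $F$ that injects into $Q'$. The cocycle $c$ has trivial kernel on $\mathcal G'_F$, so such a map would contradict (G2) and (G3).

An element $h\in G$ of infinite order is *vertical at $y$* if $\langle h\rangle\prec_yN'$. On the set where $h$ is not vertical, $c$ is nowhere trivial on $\mathcal G_{\langle h\rangle}$. There Lemma 3.3 gives a largest equivariant map $\xi_h$ to $\partial^{(2)}Q'$. By uniqueness, an arrow $\gamma$ from $x$ to $y$ with $\rho(\gamma)=k$ satisfies
$$\xi_{khk^{-1}}(y)=c(\gamma)\,\xi_h(x).\tag{1}$$

**Lemma 4.2.** *Let $h,h_1,h_2\in G$ have infinite order. The following hold at almost every point.*

1. *If a nonabelian free subgroup centralizes both $h_1$ and $h_2$, then either both are vertical or neither is.*
2. *If $h_1,h_2$ commute with $h$ and generate a nonabelian free group, then $h,h_1,h_2$ are not all vertical.*
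3. *If $h_1,h_2$ commute and are both vertical, then $\langle h_1,h_2\rangle\prec_yN'$.*
4. *If $h_1,h_2$ commute and neither is vertical, then $\xi_{h_1}=\xi_{h_2}$.*

*Proof.* (1) Let $F$ be the free subgroup. Suppose that over some $U$, the cocycle $c$ is trivial on $\mathcal G_{\langle h_1\rangle}$ and nowhere trivial on $\mathcal G_{\langle h_2\rangle}$. On $\mathcal G_{\langle h_1\rangle}|_U$, the cocycle $\rho'$ is $N'$-valued and nowhere trivial. Lemma 3.3 gives a map $U\to\partial^{(2)}N'$ that is $\rho'$-equivariant under $\mathcal G_F|_U$. Together with $\xi_{h_2}$, it gives an equivariant map to $\partial^{(2)}Q'\times\partial^{(2)}N'$. By Lemma 3.4 and (G3), $\mathcal G_F|_U$ is amenable, contradicting (G2).

(2) Suppose that $c$ is trivial on all three cyclic subgroupoids over $U$. The groupoid generated by $\mathcal G_{\langle h_1\rangle}|_U$ and $\mathcal G_{\langle h_2\rangle}|_U$ then has $\rho'$-labels in $N'$, and it normalizes $\mathcal G_{\langle h\rangle}|_U$. It is amenable by Lemma 3.3 and (G3), again contradicting (G2).

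(3) Apply Lemma 3.1 with $D=Q'$.

(4) By equation (1), $\xi_{h_1}$ is equivariant under $\mathcal G_{\langle h_2\rangle}$, so $\xi_{h_1}\subset\xi_{h_2}$. The reverse inclusion is symmetric. ∎

*Proof of Proposition 4.1.* By Lemmas 2.2 and 4.2(1), at almost every point, either all the elements $\bar a$ with $a\in\mathcal L_i$ are vertical or none is. In the first case we say that $\mathcal L_i$ is vertical. By (P3), the set of points where this happens is $\mathcal G$-invariant.

*Step 1: exactly one of $\mathcal L_1,\mathcal L_2$ is vertical.* Take $a\in\mathcal L_1$ carried by a one-holed torus, and $b_1,b_2\in\mathcal L_2$ generating the fundamental group of a one-holed torus in its complement. Lemma 4.2(2), applied to $\bar a,\bar b_1,\bar b_2$, shows that $\mathcal L_1$ and $\mathcal L_2$ are not both vertical.

Suppose that neither is vertical on a set of positive measure. If $a,a'\in\mathcal L_1$ are neighbors, they commute with a common element of $\mathcal L_2$. So $\xi_{\bar a}=\xi_{\bar a'}$ by Lemma 4.2(4). By Lemma 2.2, the map $\xi_{\bar a}$ does not depend on $a\in\mathcal L_1$. It is then $\mathcal G$-equivariant by (1), which contradicts $(\ast)$.

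By symmetry, it remains to prove that $N_1\prec_yN'$ on the set where $\mathcal L_2$ is vertical and $\mathcal L_1$ is not. We restrict to this set.

*Step 2: a tree of nonvertical elements.* Let
$$\Pi=\ker(p_1\colon P\to\pi_1(C))=\pi_1(C\setminus\{x_1\},x_2),$$
and view $P$ as a subgroup of $\mathrm{Aut}(\Pi)$. Fix $a\in\mathcal L_1$. On $C\setminus\{x_1\}$, it acts as the product of opposite Dehn twists along the boundary curves of a thin annulus around its loop. Let $T$ be the $\Pi$-tree dual to these two curves. As in Section 2.1, each vertex $v$ of $T$ determines a unique element $a_v\in\Pi a$ that centralizes $\Pi_v$.

Every edge of $T$ joins a vertex $v$ lying over the complement of the annulus to a vertex $w$ lying over the punctured annulus. The element $a_v$ is conjugate to $a$, so it belongs to $\mathcal L_1$. The elements $a_v$ and $a_w$ commute, and $b=a_va_w^{-1}$ generates the edge group, so $b\in\mathcal L_2$.

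Now $\bar a_v=\bar b\,\bar a_w$, where $\bar b$ is vertical and $\bar a_v$ is not. By Lemma 4.2(3), $\bar a_w$ is not vertical. So none of the elements attached to the vertices of $T$ is vertical.

*Step 3: conclusion.* Since $T$ is connected, Lemma 4.2(4) shows that the maps $\xi_{\bar a_v}$ are all equal to a single map $\xi$. The family $(\bar a_v)$ is invariant under conjugation by $N_1=\psi(P_0\cap\Pi)$. By (1), $\xi$ is $\mathcal G_{N_1}$-equivariant.

Suppose that $c$ is nowhere trivial on some $\mathcal G_{N_1}|_U$. Then Lemma 3.3 applies to this groupoid. As $N_1$ is normal in $G$, we obtain a $\mathcal G|_U$-equivariant map to $\partial^{(2)}Q'$, contradicting $(\ast)$. Hence $N_1\prec_yN'$ almost everywhere. ∎

**Remark 4.3.** Take $G'=G$ and $\Sigma=G$. The proposition says that $N'$ contains some $N_i$. Then $N'/N_i$ is a finitely generated normal subgroup of infinite index in a surface group, so $N'=N_i$. Thus $G$ is an extension of one closed hyperbolic surface group by another in exactly two ways.

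**Corollary 4.4.** *Suppose that $G'$ is also the fundamental group of a diagonal cover, with fiber subgroups $N_1',N_2'$. Then $\Sigma$ is the disjoint union of two invariant sets $\Sigma_1,\Sigma_2$, where $\Sigma_j$ is either null or an $(N_1,N_j')$-fibered coupling.*

*Proof.* Exchanging the roles of the two groups in Proposition 4.1, we find for almost every $y$ an index $j$ with $N'_j\prec_yN_1$. Applying the proposition again, we find $i$ with $N_i\prec_yN_j'$. By (P2), every element of $N_i$ has a power in $N_1$, so $i=1$.

The sets $\{y:N_1\simeq_yN_j'\}$ therefore cover $Y$. They are disjoint by (P2) and $\mathcal G$-invariant by (P3). Let $\Sigma_1,\Sigma_2$ be their saturations. ∎

## 5. Rigidity of fibered couplings

The goal of this section is the following theorem.

**Theorem 5.1.** *Let $(G,N)$ and $(G',N')$ be surface extensions. Assume that $G$ is finitely generated, and that $Q$ contains a nontrivial multitwist and a pseudo-Anosov class. Then every $(N,N')$-fibered coupling has an equivariant Borel map to $\mathrm{Comm}(G,G')$.*

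Until Section 5.4, we assume that $G$ and $G'$ are pure. In particular $N\simeq_yN'$ for almost every $y$.

### 5.1. Finding a centralized subsurface

**Lemma 5.2.** *Let $\mathcal A,\mathcal H$ be subgroupoids of $\mathcal G|_U$. Assume that $\mathcal A$ is amenable and normalized by $\mathcal H$, that $\mathcal H$ is everywhere nonamenable, and that $\rho'(\mathcal H)\subset N'$. Then $U$ is covered by countably many sets $W$, for each of which there is a subsurface subgroup $V'\le N'$ with*
$$\rho'(\mathcal H|_W)\subset V'\qquad\text{and}\qquad\rho'(\mathcal A|_W)\subset Z(V').$$
*The same holds with the roles of $G$ and $G'$ exchanged.*

*Proof.* The hypotheses pass to restrictions, so it suffices to find one such $W$. View $G'$ as a subgroup of $\mathrm{Mod}(S',*)$. Consider the pairs $(W,\tau)$, where $\tau$ is a possibly empty multicurve on $S'\setminus\{*\}$ preserved by $\rho'(\mathcal A|_W)$ and $\rho'(\mathcal H|_W)$. Choose a pair for which the component $R$ of $S'\setminus\tau$ containing $*$ has minimal complexity.

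The stabilizer of $\tau$ in the point-pushing subgroup $N'$ is $V'=\pi_1(R,*)$ [KLS09]. So $\rho'(\mathcal H|_W)\subset V'$. Since $\mathcal H|_W$ is nonamenable, $R$ is not an annulus. Hence $V'$ is a subsurface subgroup, and it injects into $\mathrm{Mod}(R\setminus\{*\})$.

Restricting $\rho'$ to $R$ gives a cocycle $c$ into $\mathrm{Mod}(R\setminus\{*\})$. It has trivial kernel on $\mathcal H|_W$, and by purity it takes values in a torsion-free subgroup. If $c$ were nowhere trivial on $\mathcal A|_W$, Lemma 3.5 would allow us to cut $R$ further, against minimality. So after shrinking $W$, the elements of $\rho'(\mathcal A|_W)$ restrict trivially to $(R,*)$. They therefore centralize $V'$. ∎

### 5.2. Multitwists and their trees

**Proposition 5.3.** *Let $t\in Q$ be a multitwist with support $\sigma\neq\emptyset$. For almost every $y$, there are a unique multicurve $\sigma'$ on $S'$ and a unique tree isomorphism $\theta\colon T_\sigma\to T_{\sigma'}$ such that $N_v\simeq_yN'_{\theta(v)}$ for every vertex $v$.*

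*Proof.* Let $E=N\langle t_v\rangle$, which does not depend on $v$.

*Step 1: if $V'\le N'$ is a subsurface subgroup and $\langle t_v\rangle\prec_yZ(V')$, then $V'\prec_yN_v$.*

Work over a set $U$ on which $\rho'(\mathcal G_{\langle t_v\rangle})\subset Z(V')$ and $\mathcal G_N=\mathcal G'_{N'}$. Put
$$\mathcal A=(\mathcal G_E\cap\mathcal G'_{Z(V')})|_U,\qquad\mathcal H=\mathcal G'_{V'}|_U.$$
Since $N'\cap Z(V')=1$, the cocycle $\mathcal A\to E/N\cong\mathbb Z$ has trivial kernel. So $\mathcal A$ is amenable. The labels of an arrow of $\mathcal H$ lie in $N\times V'$, so $\mathcal H$ normalizes $\mathcal A$.

Apply Lemma 5.2 to $\rho$. On each set $W$ that it provides, there is a subsurface subgroup $V\le N$ with $\rho(\mathcal H|_W)\subset V$ and $\rho(\mathcal A|_W)\subset Z(V)$. As $\mathcal A$ contains $\mathcal G_{\langle t_v\rangle}|_U$, a nontrivial power of $t_v$ centralizes $V$, by (G1). Hence $V\le N_v$.

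*Step 2: the subgroups $V'_v$.*

Apply Lemma 5.2 to $\mathcal G_{\langle t_v\rangle}$ and $\mathcal G_{N_v}$, on sets where $\mathcal G_N=\mathcal G'_{N'}$. Together with Step 1, this gives at almost every $y$ a subsurface subgroup $V'_v$ such that
$$N_v\simeq_yV'_v\qquad\text{and}\qquad\langle t_v\rangle\prec_yZ(V_v').$$
Subsurface subgroups are closed under roots, so by (P2) the first relation determines $V'_v$. For the same reason, $V_v'\ne N'$, and the map $v\mapsto V'_v$ is injective. Step 1 and (P2) also give the following maximality property:

$(\dagger)$ Every subsurface subgroup $V'$ with $\langle t_v\rangle\prec_yZ(V')$ is contained in $V'_v$.

Let $R_v\subset S'$ be the subsurface corresponding to $V'_v$.

*Step 3: the subgroups $V'_v$ are vertex groups of a single tree.*

Let $D$ be the set of curves on $S'$, and let $\mathcal C(y)$ be the set of curves that are $E$-periodic at $y$. Every curve is $N$-periodic, because $N\prec_yN'$. By Lemma 3.1 and purity, for every vertex $v$ we have
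$$\mathcal C(y)=\{d\in D:\langle t_v\rangle\prec_y\mathrm{Stab}_{G'}(d)\}.$$
In particular, $\mathcal C(y)$ contains every curve in $R_v$, including its boundary curves.

We claim that no curve $d\in\mathcal C(y)$ crosses $\partial R_v$. Otherwise, let $\hat R$ be the subsurface filled by $d$ and the curves of $R_v$, and let $\hat V\supsetneq V'_v$ be a corresponding subsurface subgroup. Take $h'\in Z(V_v')\cap\mathrm{Stab}_{G'}(d)$. It fixes a family of curves filling $\hat R$, so by purity it restricts trivially to $\hat R$. It thus acts on $\hat V$ as conjugation by some $n\in N'$. This element $n$ centralizes $V'_v$, so $n=1$. By (P1) we get $\langle t_v\rangle\prec_yZ(\hat V)$, contradicting $(\dagger)$.

It follows that $\sigma'=\bigcup_v\partial R_v$ is a nonempty multicurve. No curve of $\sigma'$ is a nonperipheral curve of some $R_v$, since it would then be crossed by another curve of $R_v$, which lies in $\mathcal C(y)$. So each $R_v$ is a component of $S'\setminus\sigma'$, and $V'_v$ is the stabilizer of a unique vertex $\theta(v)$ of $T_{\sigma'}$.

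If $v$ and $w$ are adjacent, then $V_v'\cap V'_w\ne1$ by (P1), so $\theta(v)$ and $\theta(w)$ are adjacent. Therefore $\theta$ is an isomorphism onto a subtree of $T_{\sigma'}$.

*Step 4: $\theta$ is surjective.*

Write $\theta_y$ for the map obtained at $y$, and fix a vertex $v$. Work over a set $U$ on which $\mathcal G_N=\mathcal G'_{N'}$, and on which $\sigma'$ and $v'=\theta_y(v)$ are constant. By (P3), an arrow of $\mathcal G|_U$ with range $y$ and labels $(n,n')\in N\times N'$ satisfies $\theta_y(nv)=n'v'$.

Let $h'\in N'$ act hyperbolically on $T_{\sigma'}$. By (G1), the image of $\theta_y$ contains $h'^{\,k}v'$ for a set of integers $k$ that is unbounded above and below. Being a subtree, it contains the axis of $h'$. These axes cover $T_{\sigma'}$, so $\theta_y$ is onto.

Uniqueness of $\sigma'$ and $\theta$ follows from that of the subgroups $V'_v$. ∎

### 5.3. A countable set of tree isomorphisms

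Fix a nontrivial multitwist in $Q$, and let $\mathcal M$ be the $Q$-orbit of its support. Let $\mathcal K$ be the set of families of tree isomorphisms $\theta_\sigma\colon T_\sigma\to T_{\sigma'}$, indexed by $\sigma\in\mathcal M$, with each $\sigma'$ a multicurve on $S'$, that satisfy the following two conditions.

**(K1)** The map $\sigma\mapsto\sigma'$ is injective.

**(K2)** Let $\sigma,\tau\in\mathcal M$, and let $e$ be an edge of $T_\sigma$. If $N_e$ acts hyperbolically on $T_\tau$, then $N'_{\theta_\sigma(e)}$ acts hyperbolically on $T_{\tau'}$, and $\theta_\tau$ maps the first axis onto the second.

The group $G\times G'$ acts on $\mathcal K$ by composition. Each factor acts freely. Indeed, by (K1), an element of $G$ or $G'$ that fixes a family acts trivially on one of the trees involved. It is then the trivial automorphism, since the surface group acts faithfully on that tree.

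**Lemma 5.4.** *For almost every $y$, the isomorphisms given by Proposition 5.3 form an element $\kappa(y)$ of $\mathcal K$. The map $\kappa$ is $\mathcal G$-equivariant.*

*Proof.* Equivariance follows from (P3) and uniqueness. If $\sigma'=\tau'$, then $T_\sigma$ and $T_\tau$ have the same vertex groups by (P2), so $\sigma=\tau$. This proves (K1).

For (K2), let $h$ generate $N_e$, and let $u$ be a vertex on its axis in $T_\tau$. Set $e'=\theta_\sigma(e)$ and $u'=\theta_\tau(u)$. By (P1), $N_e\prec_yN'_{e'}$. Work over a set $U$ on which $\sigma',\tau',e',u'$ are constant and $\rho'(\mathcal G_{N_e})\subset N'_{e'}$.

By (G1) and equivariance, $\theta_\tau(h^ku)\in N'_{e'}u'$ for a set of integers $k$ that is unbounded above and below. The cyclic group $N'_{e'}$ thus has an unbounded orbit, so it acts hyperbolically. The image of the axis of $h$ is a line whose two ends are limits of this orbit. It is therefore the axis of $N'_{e'}$. ∎

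**Lemma 5.5.** *The set $\mathcal K$ is countable.*

*Proof.* Since $Q$ contains a pseudo-Anosov class, there are $\sigma_1,\sigma_2\in\mathcal M$ that together fill $S$. Say that an edge $e$ of $T_{\sigma_1}$ *crosses* an edge $f$ of $T_{\sigma_2}$ if the corresponding geodesics cross in the universal cover. This happens if and only if $f$ lies on the axis of $N_e$, and if and only if $e$ lies on the axis of $N_f$. The crossing graph is connected, because $\sigma_1\cup\sigma_2$ fills.

Fix one crossing pair of oriented edges. We show that an element of $\mathcal K$ is determined by $\sigma_1'$, $\sigma_2'$ and the images of these two edges. Let $\theta$ and $\tilde\theta$ be two elements with the same data, and let $u_i=\tilde\theta_{\sigma_i}^{-1}\theta_{\sigma_i}$.

Suppose that $e$ crosses $f$, and that $u_1$ and $u_2$ fix them as oriented edges. By (K2), $u_2$ preserves the axis of $N_e$. It fixes the oriented edge $f$ of this axis, so it fixes the axis pointwise. Likewise, $u_1$ fixes the axis of $N_f$ pointwise. So every edge that crosses $e$ or $f$ is fixed with its orientation. By connectedness, $u_1$ and $u_2$ are trivial.

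Now let $e$ be an edge of any $T_\sigma$ with $\sigma\in\mathcal M$. The group $N_e$ acts hyperbolically on $T_{\sigma_i}$ for some $i\in\{1,2\}$. By (K2), the stabilizers of $\theta_\sigma(e)$ and $\tilde\theta_\sigma(e)$ have the same axis in $T_{\sigma_i'}$. The stabilizer in $N'$ of this line is cyclic, and both subgroups are maximal cyclic, so they are equal. They therefore correspond to the same lift of the same curve on $S'$. Hence $\theta_\sigma=\tilde\theta_\sigma$. ∎

### 5.4. End of the proof

*Proof of Theorem 5.1.* Suppose first that both groups are pure. The map $\kappa\colon Y\to\mathcal K$ takes countably many values, each defined by Borel conditions. It extends to a $(G\times G')$-equivariant Borel map $\Sigma\to\mathcal K$, and Lemma 3.6 concludes.

In general, let $G_0\unlhd G$ and $G_0'\unlhd G'$ be the kernels of the actions on the mod $3$ homology of the fibers. They are pure surface extensions that satisfy the hypotheses, and $\Sigma$ is a fibered coupling of them. We obtain a $(G_0\times G_0')$-equivariant map $\Phi\colon\Sigma\to\mathrm{Comm}(G,G')$.

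Such a map is unique, by the argument of [Kid11, Lemma 3.4]. Indeed, if $\Phi_1$ is another one, then $\Phi_1^{-1}\Phi$ descends to a map from $\Sigma/G_0'$ to the countable group $\mathrm{Comm}(G)$. It pushes the measure forward to a finite measure that is invariant under conjugation by $G_0$. Since $G$ is ICC, this measure is supported on the identity.

For $(h,h')\in G\times G'$, the map $\omega\mapsto(h,h')^{-1}\Phi((h,h')\omega)$ is also $(G_0\times G_0')$-equivariant. By uniqueness it equals $\Phi$, so $\Phi$ is $(G\times G')$-equivariant. ∎

## 6. Measure equivalence rigidity of diagonal covers

*Proof of Theorem 1.5.* Decompose the coupling as in Corollary 4.4. By Lemma 2.1, Theorem 5.1 applies to each piece of positive measure. ∎

*Proof of Theorem 1.2 and Corollary 1.3.* The group $G$ is finitely generated and ICC, and by Theorem 1.5 each of its self-couplings maps equivariantly to $\mathrm{Comm}(G)$. In the terminology of [Kid11, Definition 3.3], $G$ is coupling rigid with respect to the countable group $\mathrm{Comm}(G)$.

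Let $\Sigma$ be a coupling of $G$ with any countable group $\Lambda$. Furman's representation theorem, in the form of [Kid11, Theorem 3.5], provides a homomorphism $\Lambda\to\mathrm{Comm}(G)$ and a $(G\times\Lambda)$-equivariant map $\Sigma\to\mathrm{Comm}(G)$. Here the two groups act by left and right multiplication. The action of $G$ is free, so $G$ and $\Lambda$ are virtually isomorphic by Lemma 3.6.

If $\Sigma$ is the coupling associated with a stable orbit equivalence of free ergodic actions, the same map shows that the actions are virtually conjugate. See [Fur11, Lemma 4.18] or [Kid11, Section 3.2]. ∎

*Proof of Corollary 1.4.* Both fundamental groups are torsion-free. By Theorem 1.2, they are measure equivalent if and only if they have isomorphic finite-index subgroups. As $M$ and $X$ are aspherical, this means that they have homotopy equivalent finite covers. The signature and the Euler characteristic are multiplicative in finite covers, which gives the equality of the ratios.

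Suppose that $X\to C\times C$ has degree $d$ and constant ramification index $k$, and put $u=1-1/k$. The Hurwitz formulas give
$$\chi(X)=d(2\mathsf g-2)(2\mathsf g-2+u),\qquad K_X^2=d(2\mathsf g-2)(4\mathsf g-4+4u-u^2).$$
Since $3\,\mathrm{sign}(X)=K_X^2-2\chi(X)$, we get
$$\frac{\mathrm{sign}(X)}{\chi(X)}=\frac{k^2-1}{3k\big((2\mathsf g-1)k-1\big)}.$$
Atiyah's construction realizes $k=2$ for every $\mathsf g\ge2$, so this ratio takes infinitely many values. ∎
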